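\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{enumerate}

\title{Rigidity of knot types of clean Lagrangian intersections in $T^*\mathbb R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\AA}{\mathcal A}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\II}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\Fil}{\mathfrak F}
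\newcommand{\mm}{\mathfrak m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\wri}{wr}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a compactly supported Hamiltonian diffeomorphism of $T^*\R^3$ moves the conormal bundle of a knot $K$ so that it meets the zero section cleanly along a knot $K'$, then $K'$ is isotopic to $K$. The proof compares the Chern--Simons invariants of the two knots by counting holomorphic curves of all genera. It then shows that these invariants, with additional loops inserted, see every unitary flat connection.
\end{abstract}

\section{Introduction}\label{sec:intro}

In this paper we show that a Hamiltonian isotopy cannot change the knot along which the conormal bundle of a knot meets the zero section.

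The conormal bundle $T^*_K\R^3$ of a knot $K\subset\R^3$ intersects the zero section cleanly along $K$. Cieliebak, Ekholm and Latschev~\cite{CEL} developed the compactness theory for holomorphic curves on this pair of Lagrangians, which underlies the description of knot contact homology in~\cite{CELN}. The motivating question is how much of the embedding $K$ is remembered by symplectic topology. A smooth isotopy of the conormal bundle can turn the intersection into any other knot. Whether a Hamiltonian isotopy can change it at all is the question posed by Asano and Okamoto~\cite{AO}, a version of a question of Smith~\cite[Question~1.5]{GP}. Our main result answers it.

\begin{thm}[Rigidity]\label{thm:rigid}
Let $K,K'\subset\R^3$ be knots and let $\varphi$ be a compactly supported Hamiltonian diffeomorphism of $T^*\R^3$. Suppose that $\varphi(T^*_K\R^3)$ intersects the zero section cleanly along $K'$. Then $K'$ is isotopic to $K$ in $\R^3$, and $\varphi^{-1}(K')$ is isotopic to $K$ in $T^*_K\R^3$.
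\end{thm}

The proof has a symplectic and a topological half. Let $H_N$ be the $U_q(\mathfrak{gl}_N)$ link invariant. We write $K_\lambda$ for $K$ with the zero framing, coloured by a dominant weight $\lambda$. All other links carry the vector representation. The symplectic half is the following; see Section~\ref{sec:compare} for the precise statement.

\begin{thm}[Comparison]\label{thm:comp}
In the situation of Theorem~\ref{thm:rigid}, for each $N$ and each framed link $\Gamma$ in the complement of $K$ there is a finite linear combination $\Gamma'$ of framed links in the complement of $K'$ such that
$$H_N(K_\lambda\cup\Gamma)=H_N(K'_\lambda\cup\Gamma')\qquad\text{for all }\lambda .$$
\end{thm}

The topological half is Theorem~\ref{thm:flat}. It says that the large level asymptotics of the $SU(N)$ Witten--Reshetikhin--Turaev invariants of links in a closed $3$-manifold detect every flat $SU(N)$ connection, however degenerate. Together the two halves show that a Dehn filling of $K$ has no more unitary representations than the same filling of $K'$. Residual finiteness then finishes the proof.

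\medskip

To put Theorem~\ref{thm:rigid} into context, recall that the Legendrian isotopy class of the unit conormal torus determines the knot~\cite{Sh,ENS}. A clean intersection gives only a Lagrangian cobordism between two such tori, and a cobordism transports information in one direction. Okamoto~\cite{O1,O2} used it to compare augmentation varieties, and proved the theorem when $K$ is the unknot. Asano and Okamoto~\cite{AO} obtained an epimorphism from the group of $K$ onto that of $K'$. They deduced the theorem when $K$ is a $(2,q)$-torus knot or the figure-eight knot. For unknotted intersections of spheres see~\cite{GP,SW,AL}. The remaining difficulty is to show that the epimorphism has no kernel. For example, one must exclude that a complicated knot is untied.

We use curves of all genera for this. The element $\Gamma'$ is a skein-valued curve count in the sense of Ekholm and Shende~\cite{ES1}. It is a variant of the skein trace of Ekholm, Longhi, Park and Shende~\cite{ELPS}. Our Lagrangian is unbounded in the fibres, so we prove the required properties of the trace directly. As pointed out in~\cite{CEL}, in dimension three index arguments do not bound the topology of the curves. We need no such bound: a bound on the length of the boundary~\cite{GS,Du} suffices.

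The semiclassical view of quantum invariants in Section~\ref{sec:flat} goes back to Witten, and was developed for $SU(2)$ by Charles and March\'e~\cite{ChM} among others. The auxiliary torus that removes reducible connections is a standard device in instanton theory, cf.~\cite{KM}. For isolated singularities, the lemma in the appendix is due to Jeddi~\cite{Je}.

\medskip

Besides published results we use two groups of preprints. One is~\cite{AO}, whose results we recall in Section~\ref{ss:setup}. The other is~\cite{ES1,ES2,Pa}, which we need only for classes without multiple covers (Theorem~\ref{thm:ES}). Our method depends on dimension three and on the connectedness of $K'$. It would be interesting to treat links.

\section{Local theory}\label{sec:local}

On cotangent bundles we use $\om=-d\theta$, where $\theta$ is the Liouville form. Consider the flat tube $T^*(\R/l\Z\times D^2_\rho)$, where $l\ge1$ and $D^2_\rho$ is a disc of radius $\rho$. It has complex coordinates $\zeta=s+i\sigma$ and $w=x+i\xi\in\C^2$, where $(s,x)$ are the base coordinates. For $T\geq2$ let
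$$L=\{x=0,\ \sigma=T\}$$
be the shifted conormal bundle of the core. Let $u$ be a compact connected nonconstant holomorphic curve with Lagrangian boundary in a manifold containing the tube. We assume:
\begin{enumerate}[({F}1)]
\item outside a closed subset $\Omega\subset\{\sigma\le T-1\}$ of the tube, the complex structure is standard and the only boundary condition is $L$;
\item over any $s$-interval of length one, the part of $u$ in the tube has area at most $A$.
\end{enumerate}
The monotonicity lemma gives a constant $D=D(A)$ with the following property. A connected subset of $u$ on which $s$ is constant has diameter less than $D$, provided it keeps distance $\frac12$ from $\Omega$ and from $\{|x|=\rho\}$. We assume $\rho>3D+3$.

\begin{lemma}\label{lem:local}
\begin{enumerate}[(a)]
\item We have $\sigma\le T$ at all points of $u$ with $|x|\le D+1$.
\item No interior point of $u$ maps to $L$, and $s$ has negative derivative along each boundary circle on $L$.
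\item Every boundary point on $L$ is within distance $D+1$ of $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\zeta\circ u$ is constant near a point with $\sigma\ge T$ and $|x|\le D+1$. By unique continuation and the diameter bound, all of $u$ lies in a fibre of $\zeta$, with boundary on $i\R^2$. Then $u$ is constant by Stokes' theorem. So $\zeta\circ u$ is an open map at the interior points considered below.

If (a) fails at a point with $\zeta=s_0+i\sigma_0$, consider its connected component in $u^{-1}\{s=s_0,\ \sigma\ge\sigma_0\}$. This set is compact by the diameter bound. The maximum of $\sigma$ on it contradicts openness.

Part (b) follows from (a), openness and Hopf's lemma.

If (c) fails at a point with $s=s_0$, its component in $u^{-1}\{s=s_0\}$ is compact and avoids $\Omega$. By (b) the minimum of $\sigma$ on it is less than $T$. So the minimum is attained at an interior point, which is impossible.
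\end{proof}

\section{Global theory}\label{sec:global}

\subsection{Setup}\label{ss:setup}

Let $K,K',\varphi$ be as in Theorem~\ref{thm:rigid}. Let $E,E'\subset S^3$ be the knot exteriors, with meridians and longitudes $\mu,\ell$ and $\mu',\ell'$. We identify the unit conormal tori $\Lambda_K,\Lambda_{K'}$ with $\p E,\p E'$. We use the following facts from~\cite{AO}.
\begin{enumerate}
\item[(W)] After modifying $\varphi$ near $K'$, the Lagrangian $\varphi(T^*_K\R^3)$ agrees with $T^*_{K'}\R^3$ near the zero section. So $W=\varphi(T^*_K\R^3)\setminus K'$ is an exact cobordism from $\Lambda_{K'}$ to $\Lambda_K$. For a suitable orientation of $K'$, the classes $\mu',\ell'$ form a basis of $H_1(W)$, in which $\mu=\mu'$ and $\ell\in\ell'+\Z\mu'$.
\item[(E)] There is an epimorphism $\pi_1E\to\pi_1E'$ taking $(\mu,\ell)$ to $(\mu',\ell')$, for a suitable orientation of $K'$.
\item[(S)] Let $\Sh_K$ be the category of complexes of sheaves on $\R^3$ constructible with respect to $K$. There is a fully faithful functor, due to Li~\cite{Li},
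$$\Theta:\Sh_{K'}\times_{\Loc(\Lambda_{K'})}\Loc(W)\to\Sh_K ,$$
and the microlocalization of $\Theta(F,\EE)$ along $\Lambda_K$ is the restriction of $\EE$.
\end{enumerate}

Fix $N\ge1$. Let $R$ be the ring of complex rational functions of $q^{1/2N}$ that are regular at $1$. Put $z=q^{1/2}-q^{-1/2}$ and $a=q^{N/2}$. The completion of $R$ is $\C[[z]]$. For an oriented $3$-manifold $Y$, let $\Sk(Y)$ be the $R$-module spanned by framed oriented links modulo the HOMFLYPT relations: $\Gamma_+-\Gamma_-=z\Gamma_0$, a positive kink equals $a$, and a trivial circle equals $[N]=(a-a^{-1})/z$. Its $z$-adic completion is $\widehat\Sk(Y)$.

The quotient $\PP(Y)=\Sk(Y)/z$ is the polynomial algebra on the nontrivial conjugacy classes of $\pi_1Y$. Its elements define \emph{trace functions} on the $N$-dimensional representations of $\pi_1Y$. For an ideal $I\subset\PP(Y)$, let $\Fil^m(I)$ be the $R$-span, in the free module on links, of the expressions
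\begin{equation}\label{eq:fil}
z^j\,f_1\sqcup\dots\sqcup f_r\sqcup g,\qquad 2j+r\ge m .
\end{equation}
Here $g$ is a link, and each $f_i$ is a complex linear combination of links whose class lies in $I$. Links occurring in different factors are disjoint, and $\sqcup$ is extended multilinearly.

\subsection{Structure of the cobordism}

\begin{prop}\label{prop:product}
The knot $\varphi^{-1}(K')$ is isotopic to $K$ in $T^*_K\R^3$. In particular $W\cong T^2\times\R$.
\end{prop}

\begin{proof}
The manifold $W$ is the complement of the link formed by $\varphi^{-1}(K')$ and the axis of the solid torus $T_K^*\R^3$. We must show that this is the Hopf link. If it is not, a theorem of Xie and Zhang~\cite{XZ} gives an irreducible representation $\pi_1W\to SU(2)$. The image of $\mu'$ is not central, because filling $\mu'$ yields a solid torus. After tensoring with a character we obtain an irreducible local system $\EE$ on $W$ whose restriction to $\Lambda_{K'}$ is a sum of two characters, with values $(t_1,1)$ and $(1,t_2)$ on $(\mu',\ell')$, where $t_1\ne1$.

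Since knots have codimension two, $\Sh_K$ has a perverse $t$-structure. A perverse sheaf is a quadruple $(\FF,\GG,u,v)$. Here $\FF$ and $\GG$ are local systems on $\R^3\setminus K$ and on $\Lambda_K$, the maps are $u:\FF|_{\Lambda_K}\to\GG$ and $v:\GG\to\FF|_{\Lambda_K}$, and the meridian acts by $1-vu$ and $1-uv$. Up to a fixed sign character, $\GG$ is the microlocalization. Let $\OO$ be the constant perverse sheaf. For $K'$ let $F_t$ be the perverse sheaf with $\FF$ and $\GG$ of rank one and meridian holonomy $t\neq1$. Let $F$ be the sum of $F_{t_1}$ and the rank one perverse sheaf on $K'$ with holonomy $t_2$. Absorbing the sign character into $\EE$, we get an object $(F,\EE)$. Its endomorphisms of degree zero are scalars, since they are determined by their action on $\EE$.

The image of $\OO$ is a complex of constant sheaves with endomorphisms $\C$, hence a shift $\OO[d]$. We claim $d=0$. For any complex with stalk $A$ near infinity there is a triangle $R\Gamma_c\to R\Gamma\to A\oplus A[-2]$. Its first two terms are determined by the morphisms to and from $\OO$. For generic $t$, the sheaf $F_t$ has no cohomology over $S^3$, so its $R\Gamma_c$ and $R\Gamma$ are one-dimensional and lie in adjacent degrees. Extend its microlocalization over $W$ and apply $\Theta$. By full faithfulness and the triangle, the stalk of the image is that of $F_t$ shifted by $d$. But the meridian acts nontrivially on the microlocalization of the image, so the perverse cohomology in degree zero has nonzero stalk. Hence $d=0$.

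Now let $G=\Theta(F,\EE)$. Its perverse cohomology sheaves in nonzero degrees are constant. An extreme one would give a morphism of negative degree to or from $\OO$, and $F$ has no such morphism. So $G=(\FF,\GG,u,v)$ is perverse. The Euler characteristic of $\Hom(\OO,G)$ is the rank of $\FF$, so this rank is one. Moreover $\GG$ has rank two, and the meridian acts on it with determinant $t_1\ne1$. Hence $vu\neq0$ and $\GG=\operatorname{im}u\oplus\ker v$. So $G$ is decomposable, contradicting full faithfulness.
\end{proof}

\subsection{The surgered Lagrangian}

From now on we work in $T^*S^3$. Write $S^3=E\cup_\T V$, and let $r$ be a collar coordinate for the torus $\T$ which is positive in $E$. Let $B\subset E$ be a small ball around $\infty$, away from the support of $\varphi$. Perform Lagrangian surgery on the zero section and $\varphi(T^*_K\R^3)$ along $K'$. Then apply the geodesic flow for a short time near infinity in the fibres. By (W) and Proposition~\ref{prop:product} we obtain an embedded oriented Lagrangian $M$ with these properties.
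\begin{enumerate}[({M}1)]
\item $M$ is diffeomorphic to the interior of $E'$.
\item Over $B$, it is the zero section with its usual orientation.
\item Outside a compact set it is the half conormal bundle $\R_+dr$ of $\T$. The resulting identification $\p E\cong\p E'$ preserves orientations and meridians.
\end{enumerate}
Since $H_1(M)$ is generated by a meridian in the conical end, $M$ is exact and has Maslov class zero. We frame $K'$ by the image of $\ell$. This will turn out to be the zero framing.

The count in~\cite{ES1} requires a spin structure and a locally finite $4$-chain $C$ with $\p C=2M$. Choose a nowhere vanishing $1$-form $\beta$ on $S^3$ which equals $dr$ near $\T$, and put
$$C_0=\R_+\beta|_E-\R_+\beta|_V+\R_-\beta .$$
Its boundary is twice the cycle $M_0=E\cup\R_+dr|_\T$. The difference $M-M_0$ is a compact cycle over $S^3\setminus B$, so it bounds there. Hence we can take $C=C_0$ over $B$ and outside a compact set.

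As in~\cite{ES1}, we arrange that $C$ leaves $M$ in the directions $\pm J\eta$ for a vector field $\eta$ on $M$, which frames the boundaries of curves. We also choose a $2$-chain $c\subset M\setminus B$ bounding the remaining intersection of $C$ with $M$. The spin structure and $c$ can be changed by classes in $H^1(M;\Z/2)$ and $H^1(M;\Z)$. We fix these choices in Section~\ref{ss:front}.

\subsection{Counting curves}

Let $\Gamma\subset S^3\setminus\T$ be an oriented link. Choose disjoint tubes around its components, avoiding $\T$, and a metric $g$ in which they are isometric to $\R/l_i\Z\times D^2_\rho$ with $l_i\ge1$. Let $L_\Gamma$ be the union of the shifted conormal bundles from Section~\ref{sec:local}, and let $J_g$ be the Sasaki almost complex structure. We call these data and a compatible $J$ \emph{admissible} if the following hold.
\begin{enumerate}[({A}1)]
\item Over the tubes, $M\subset\{\sigma<T-1\}$. Near $L_\Gamma$ we have $C=C_0$. Along $\Gamma$, the covector $ds$ is not a multiple of $\beta$.
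\item $J$ is $C^0$-close to $J_g$. It equals $J_g$ outside a compact set, and over the tubes on $\{\sigma\ge T-1\}$.
\item $\rho$ is large compared with $A=T\sum l_i$.
\end{enumerate}
Choosing first $T$ and then $\rho$, we can lift any compact family of pairs $(\Gamma,ds)$ with $ds$ nowhere a multiple of $\beta$ to a family of admissible data.

We consider curves with boundary on $M\cup L_\Gamma$ that wind once around each component of $L_\Gamma$, in the direction of decreasing $s$. They have area $A$.

\begin{lemma}\label{lem:curves}
The nonconstant part $u$ of a stable map in this class has the following properties.
\begin{enumerate}[(a)]
\item It has exactly one boundary circle on each component of $L_\Gamma$, and this circle is a graph over the core.
\item Each component of $u$ has boundary on both $M$ and $L_\Gamma$.
\item It lies in a compact set that depends only on the data.
\item It is simple.
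\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{lem:local}(b).

Exactness of $M$ forces each component to have boundary on $L_\Gamma$. On $L_\Gamma$, the form $\theta$ agrees with the pullback of the form $\alpha$ obtained by cutting off $T\,ds$ in the tubes, and $|d\alpha|=O(T/\rho)$. So the area of a component without boundary on $M$ is at most $O(T/\rho)$ times itself. This proves (b).

By Lemma~\ref{lem:local}(c) the norm $|p|$ of the covector is bounded on the boundary on $L_\Gamma$. At infinity $|p|$ is plurisubharmonic, and satisfies the Neumann condition along the conical end of $M$. The maximum principle gives (c).

For (d), the image of $u$ outside $M\cup L_\Gamma$ is a holomorphic subvariety. Let $Z$ be the union of its irreducible components of multiplicity at least two. By (a) and Lemma~\ref{lem:local}(b), $Z$ stays away from $L_\Gamma$. Choose a primitive of $\om$ that vanishes at all points of $M$, and cut it off in the $\eps$-neighbourhood of $M$. By Stokes' theorem the area of $Z$ is bounded by a constant times its area in that neighbourhood. Letting $\eps\to0$ shows that $Z$ is empty.
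\end{proof}

We use the following result of Ekholm and Shende~\cite{ES1,ES2}, with the orientation convention worked out by Parker~\cite{Pa}.

\begin{thm}\label{thm:ES}
Consider spin Lagrangians of Maslov class zero, with $4$-chains, in a symplectic Calabi--Yau threefold. Fix a relative class in which all stable maps lie in a compact set and have simple nonconstant part. For generic $J$ there are finitely many curves without constant components of each Euler characteristic. They are regular and embedded, and their interiors avoid the Lagrangians. Weight each curve by its sign, by $z^{-\chi}$, and by $a$ to the power of its linking number with the Lagrangian. Then along a generic path of such data, the weighted sum of the boundaries changes only by multiples of the HOMFLYPT relations.
\end{thm}

Every component of our curves enters the region where (A2) allows perturbations, so genericity can be achieved among admissible data. By Lemma~\ref{lem:local}(b) no degeneration takes place on $L_\Gamma$, and we record only the boundary on $M$:
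$$\Phi(\Gamma)=\sum_u\eps(u)\,z^{-\chi(u)}a^{\lk(u)}\,\p_Mu\ \in\ \widehat\Sk(M).$$
Here $\lk(u)=\hat u\cdot C+\p_Mu\cdot c$, where $\hat u$ is $u$ together with the linear homotopy in $L_\Gamma$ from its boundary to the core. By Lemma~\ref{lem:curves}(b), $\chi(u)\le0$. We give $L_\Gamma$ the spin structure induced from $S^3$. We normalize by one universal sign per component, so that the flat annulus $\{w=0,\ 0\le\sigma\le T\}$ between the zero section and $L_\Gamma$ counts $+1$.

By Theorem~\ref{thm:ES}, $\Phi(\Gamma)$ is constant along paths of admissible data. When $ds$ passes through a multiple of $\beta$, the core crosses $C_0$, and all numbers $\lk(u)$ change by the same amount $\pm1$. Over $E$ this sign follows the same rule as for the zero section, where $\Phi(\Gamma)$ is $\Gamma$ framed by $\beta$. So $\Phi$ is an invariant of framed links in $E$. An isotopy of a component in $V$ multiplies $\Phi$ by a power of $a$ that does not depend on the components in $E$.

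\subsection{Locality}

\begin{prop}\label{prop:locality}
Let $\Gamma_0$ be a tangle in $E\setminus B$, and fix finitely many tangles $\tau\subset B$ with the same endpoints. There is a power series $\Phi(\Gamma_0)$ of tangles in $M\setminus B$ such that $\Phi(\Gamma_0\cup\tau)=\Phi(\Gamma_0)\cup\tau$ for each $\tau$.
\end{prop}

\begin{proof}
{\bf Step 1: Stretching.}
Choose admissible data for the links $\Gamma_0\cup\tau$ that agree outside $B$. We take $J=J_g$ over $B$ and over a collar $S^2\times[0,4]$ of $\p B$, on which $g$ is a product and $\Gamma_0$ is radial. Now stretch the collar, keeping $T$ fixed.

The total area grows, but (F2) holds uniformly. Indeed, let $\phi$ be a nondecreasing map compressing the collar to its original length. The pullback $\om_\phi$ of $\om$ under $(s,\sigma)\mapsto(\phi(s),\sigma)$ is nonnegative on complex lines and has integral $A$. We can choose $\phi$ to have slope one on any given unit interval. Hence Lemma~\ref{lem:curves} holds throughout the stretching, with a uniform bound on $|p|$, and the count does not change.

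{\bf Step 2: The limit.}
Curves of bounded Euler characteristic converge to holomorphic buildings~\cite{BEHWZ}. The hypersurface $T^*S^2\times\R$ has Reeb field $\p_\sigma$. It has no closed orbits, and one nondegenerate chord for each strand. By Lemma~\ref{lem:curves}(a), each chord occurs once between consecutive levels. In an intermediate level the projection to $T^*S^2$ has boundary on the zero section and on fibres. It is therefore constant, and such a level is trivial.

Consider the level over $B$. Here the whole tube and both boundary conditions are flat. As in the proof of Lemma~\ref{lem:local}(c), from each boundary point on $L_\Gamma$ we can follow the curve at constant $s$, inside the tube, down to $\sigma=0$. So the integral of $d\phi(s)\wedge d\sigma$ over the part in the tubes is already at least the total $\om_\phi$-area prescribed by Stokes' theorem. It follows that $w$ is constant, hence zero, and that there are no other components. Thus this level consists of the flat strips and annuli over $\tau$. They are regular, since their normal operator is $\bar\p$ with boundary conditions $\R^2$ and $i\R^2$.

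The outer level $v$ solves a problem that does not involve $\tau$. It is simple by the proof of Lemma~\ref{lem:curves}(d). So for generic $J$ it is regular and embedded, with interior disjoint from $M$, and constant components are excluded by~\cite{ES2}. Gluing along nondegenerate chords (see e.g.~\cite[Appendix~A]{Lip}) gives, for a long collar, a bijection $v\mapsto v\#\tau$ between the rigid outer curves and the curves we count. The boundary of $v\#\tau$ is $\p_Mv\cup\tau$. Its Euler characteristic is independent of $\tau$. So is its linking number, because the interiors of the flat strips avoid $C$.

{\bf Step 3: Signs.}
The sign $\eps(u)$ is defined by an orientation of the determinant line of the normal operator. We describe a second orientation. Deform the normal boundary value problem, compatibly with the spin structures, to the trivial problem $(\C\otimes\R^2,\R\otimes\R^2)$ modified at finitely many interior points. The trivial problem is complex linear for the rotation of $\R^2$, and the modifications change the determinant by complex vector spaces. This defines a sign $\eps'(u)$ which is multiplicative under gluing along strip-like ends.

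The quotient $\eps/\eps'$ depends only on the topological type of the domain, and is multiplicative under disjoint unions. Smoothing a boundary crossing attaches a band to the domain. This changes $\eps$ by a universal sign~\cite{Pa}. It changes $\eps'$ by a universal sign because it is a local modification. Every bordered surface arises from discs by attaching bands, so $\eps/\eps'=(\pm1)^\chi$.

Hence $\eps(v\#\tau)$ is the product of a sign depending on $v$ and a sign depending on $\tau$. Take for $M$ the zero section and for $v$ the flat strips. Then all signs $\eps(v\#\tau)$ are $+1$, so the second factor is independent of $\tau$.
\end{proof}

Any small ball in $E$ can be moved to $B$. So $\Phi$ descends to a map $\Sk(E)\to\widehat\Sk(M)$. It also takes a link containing the $q$-antisymmetrizer on $N+1$ strands to a series of such links.

\subsection{Crossing the front}\label{ss:front}

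For an oriented simple closed curve $\gamma\subset\T$, let $\gamma^+\subset E$ and $\gamma^-\subset V$ be its push-offs, with the surface framing. By (M3), $\gamma$ also acts on $\widehat\Sk(M)$.

\begin{prop}\label{prop:front}
There is a character $\kappa:H_1(\T)\to\pm a^\Z$ such that for every link $\Gamma\subset E$ outside the collar
$$\Phi(\Gamma\cup\gamma^+)=\Phi(\Gamma\cup\gamma^-)+\kappa(\gamma)\,\gamma\cdot\Phi(\Gamma).$$
\end{prop}

\begin{proof}
The end of $M$ is the product of the zero section of $T^*\T$ with a vertical ray in the $(r,p_r)$-plane. Let $M_h$ be obtained by bending this ray at height $h$: it runs horizontally from $r=0$ to $r=-2$, and then continues vertically. We bend $C$ in the same way. Move $\gamma^+$ from $r=1$ to $r=-1$, and simultaneously move the upper part of the ray from $r=0$ to $r=-2$. This is a path of data to which Lemma~\ref{lem:curves} applies. So $\Phi(\Gamma\cup\gamma^+)$ is the count for $M_h$ and $\Gamma\cup\gamma^-$.

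Fix generic admissible data for $M$ and $\Gamma\cup\gamma^-$, with $r$ a linear function of $x$ on the tube of $\gamma^-$. Then let $h$ be large. Over this tube $M_h$ has one additional flat sheet $\{p=h\,dr\}$. By Lemma~\ref{lem:local}(c), a boundary circle on $L_\gamma$ either lies in a compact set independent of $h$, or lies within bounded distance of this sheet.

In the second case monotonicity confines the connected curve to the flat region. Its $w$-component then has zero area, so the curve is the flat annulus.

Now consider a connected curve whose boundary on $L_{\Gamma\cup\gamma}$ is low. Let $F(t)$ be the flux of $|p|$ through the level $t$. Between a fixed level $t_0$ and the bend, $F$ is nondecreasing, and the area between two levels is the increment of $tF(t)$. If the curve reaches the bend, monotonicity bounds $F(t_0+1)$ from below, so the area is at least a constant times $h$. For large $h$ this is impossible. Hence the curve is one of those counted for $M$.

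The curves for $M_h$ are therefore the curves counted by $\Phi(\Gamma\cup\gamma^-)$, and the unions of the flat annulus with the curves counted by $\Phi(\Gamma)$. The interior of the annulus has $\sigma>0$ and so avoids $C$. The additional sheet is positively oriented. So the weight of the annulus is $a^{\gamma\cdot c}$ times the difference of the spin structures of $M$ and $S^3$ along $\gamma$. This is a character of $\gamma$.
\end{proof}

We choose $c$ and the spin structure on $M$ so that $\kappa(\mu)=1$.

\subsection{Filtration and length}

\begin{prop}\label{prop:fil}
The reduction of $\Phi$ modulo $z$ is an algebra homomorphism $\Phi_0:\PP(E)\to\PP(E')$. If $\Phi_0(I)\subset I'$ and $e\in\Fil^m(I)$, then
$$\Phi(e)=e_1+z^m\sum_{i=1}^nc_i\,\Gamma_i$$
with $e_1\in\Fil^m(I')$, finitely many links $\Gamma_i$, and $c_i\in\C[[z]]$.
\end{prop}

\begin{proof}
Let $e$ be as in~\eqref{eq:fil}. Make all links that occur disjoint, and use one generic admissible datum for their union. A curve is a union of connected curves, one for each block of a partition of the components of the link. By Lemma~\ref{lem:curves}(b), a connected curve for a block of size $t$ has $-\chi\ge t-1$. Modulo $z$ only annuli survive, so $\Phi_0$ is multiplicative.

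Write the weight of each annulus as its sign plus a multiple of $z$. Call that multiple, and the weight of any other connected curve, a \emph{correction}. Corrections of total order $j'$ involve at most $2j'$ of the factors $f_i$. If we fix the corrections and all choices in the factors they involve, each remaining factor sums to a representative of $\Phi_0(f_i)$. So the terms of order less than $m$ add up to an element of $\Fil^m(I')$.

By the reverse isoperimetric inequality~\cite{GS,Du}, the length of $\p_Mu$ is at most a constant times $A$, whatever the topology of $u$. Triangulate the compact part of $M$ that the curves can reach. By Crofton's formula, each $\p_Mu$ is isotopic to a link meeting the $2$-skeleton in a bounded number of points. The skein module of a ball with fixed endpoints is finitely generated. So all the links $\p_Mu$ lie in a finitely generated submodule of $\Sk(M)$.
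\end{proof}

\section{Comparison of link invariants}\label{sec:compare}

For a link $\Gamma\subset E$, let $Z_K(\Gamma)$ be the function $\lambda\mapsto H_N(K_\lambda\cup\Gamma)$ on the dominant weights of $GL_N$. Define $Z_{K'}$ in the same way.

\begin{thm}\label{thm:identity}
The framing of $K'$ given by (M3) is the zero framing, and $Z_K=Z_{K'}\circ\Phi$.
\end{thm}

\begin{proof}
Put $\Psi=Z_{K'}\circ\Phi$. By Proposition~\ref{prop:locality}, both $\Psi$ and $Z_K$ factor through $\Sk(E)$ and kill the antisymmetrizer on $N+1$ strands.

{\bf Step 1: The boundary torus.}
After inverting $z$, the skein algebra of $\T$ contains elements $P_v$, $v\in\Z^2\setminus0$, with
$$[P_v,P_{v'}]=\{\det(v,v')\}\,P_{v+v'},\qquad\{n\}=q^{n/2}-q^{-n/2};$$
see Morton and Samuelson~\cite{MS}. For primitive $v=(j,k)$, the element $P_v$ is the simple closed curve $j\mu+k\ell$. The element $P_{(j,0)}$ is an $R$-combination of links near the meridian, with trace function $\tr\mu^j$.

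This algebra acts on functions of $\lambda$, compatibly with $Z_K$ and $Z_{K'}$. Each $P_{(j,0)}$ acts by multiplication by a function. The element $P_{(j,1)}$ takes $F$ to $\sum_it_i(\lambda)^jF(\lambda+e_i)$, where $t_i(\lambda)$ is $q^{\pm\lambda_i}$ times a constant and the sum runs over dominant $\lambda+e_i$.

Let $\kappa$ act on the algebra through its grading by $H_1(\T)$. Call $P$ \emph{compatible} if $\Psi(Pf)=\kappa(P)\Psi(f)$ for all $f$. Such elements form a subalgebra.

Apply Proposition~\ref{prop:front} to a contractible $\gamma$. The first and last terms both equal $[N]\Phi(\Gamma)$, so $\Phi(\Gamma\cup\gamma^-)=0$. The curve $\mu^-$ is a trivial knot in $V$, so $P_{(1,0)}$ is compatible. The push-offs into $V$ of $P_{(j,\pm1)}$ and $P_{(0,\pm1)}$ are isotopic. So $P_{(j,\pm1)}-b_j^\pm P_{(0,\pm1)}$ is compatible for some power $b_j^\pm$ of $a$. Now
\begin{multline*}
[P_{(1,-1)}-b^-_1P_{(0,-1)},\ P_{(j,1)}-b^+_jP_{(0,1)}]\\
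=\{j+1\}P_{(j+1,0)}-b^-_1\{j\}P_{(j,0)}-b^+_j\{1\}P_{(1,0)} .
\end{multline*}
By induction all $P_{(j,0)}$ with $j\ge1$ are compatible.

{\bf Step 2: Continuity.}
Let $\mm$ be the ideal of the trivial representation, in $\PP(E)$ or in $\PP(E')$. For fixed $\lambda$, both $Z_K$ and $Z_{K'}$ take $\Fil^m(\mm)$ to multiples of $z^{\lceil m/2\rceil}$. To see this, expand every crossing, cup and cap of a diagram in powers of $z$. A term of order $j$ has corrections on at most $2j$ factors. Every other factor contributes its trace at the trivial representation.

Let $n(\gamma)$ be the signed number of annuli for a knot $\gamma\subset E$. It does not depend on $N$. For $N=1$, the vanishing of the antisymmetrizer gives $n(\gamma\gamma')=n(\gamma)n(\gamma')$. Step~1 gives $n(\mu)=1$. So $n\equiv1$, which means $\Phi_0(\mm)\subset\mm$. By Proposition~\ref{prop:fil}, $\Psi$ has the same continuity property as $Z_K$.

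{\bf Step 3: Proportionality.}
Fix $\lambda$, and let $c_\lambda\in1+z\C[[z]]$ be the ratio of $\Psi(\varnothing)=H_N(K'_\lambda)$ to $H_N(K_\lambda)$. By Step~1, the functional $\Psi-c_\lambda Z_K$, evaluated at $\lambda$, kills all polynomials in the $P_{(j,0)}$, $j\ge1$.

Suppose that it is nonzero. Divide it by the largest possible power of $z$ and reduce modulo $z$. We get a nonzero functional on $\PP(E)$ which kills the antisymmetrizer relations and, by Step~2, some power $\mm^m$. Let $Q$ be the quotient of $\PP(E)$ by these. To reach a contradiction it suffices to show that $Q$ is generated by the classes of the $\mu^j$, $j\ge1$.

Let $G=\pi_1E$, let $\mathfrak a\subset\C[G]$ be the augmentation ideal, and let $t:Q[G]\to Q$ be the tautological trace. Let $Q'$ be the quotient of $Q[G]$ by the kernel of the form $t(xy)$. The antisymmetrizer relations say that the Cayley--Hamilton identity of degree $N$ holds in $Q'$. For $x\in\mathfrak a$ all $t(x^j)$, $j\geq1$, lie in $\mm$, so $x^N\in\mm Q'$. By the Nagata--Higman theorem a power of $\mathfrak a$ maps into $\mm Q'$. So $t$ kills some power $\mathfrak a^n$. Since $\mu$ generates $H_1(G)$, we have $\C[G]=\C[\mu]+\mathfrak a^n$. This proves the claim, and so $\Psi=c_\lambda Z_K$ at $\lambda$.

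{\bf Step 4: The constant.}
Compatibility of $P_{(1,1)}-b_1^+P_{(0,1)}$ now gives
$$\sum_i\bigl(t_i(\lambda)-b_1^+\bigr)\bigl(c_\lambda-\kappa(\ell)c_{\lambda+e_i}\bigr)Z_K(f)(\lambda+e_i)=0\quad\text{for all }f .$$
The functionals $Z_K(\cdot)(\lambda+e_i)$ are linearly independent, since they are eigenvectors of the meridian with distinct eigenvalues. So $c_\lambda=\kappa(\ell)c_{\lambda+e_i}$ when the entries of $\lambda$ are large and distinct. In particular $\kappa(\ell)$ is a power of $a$.

Each Taylor coefficient of $c_\lambda$ is a polynomial in $\lambda$, and $c_0=1$. Hence $c_\lambda=\kappa(\ell)^{-|\lambda|}$ for all $\lambda$, where $|\lambda|=\sum\lambda_i$. On the other hand, the coefficient of $z$ in $c_\lambda$ is half the framing of $K'$ times the quadratic Casimir. So the framing is zero, $\kappa(\ell)=1$ and $c_\lambda=1$.
\end{proof}

The next statement contains Theorem~\ref{thm:comp}.

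\begin{corollary}\label{cor:rational}
Suppose $\Phi_0(I)\subset I'$. For each $e\in\Fil^m(I)$ there is $e'\in\Fil^m(I')$ with $Z_K(e)=Z_{K'}(e')$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:fil} and Theorem~\ref{thm:identity}, the equations
$$Z_K(e)(\lambda)-Z_{K'}(e_1)(\lambda)=z^m\sum_ic_i\,Z_{K'}(\Gamma_i)(\lambda)$$
have a solution $(c_i)$ in $\C[[z]]$. They are linear equations over $R$ in finitely many unknowns. Since $R$ is Noetherian and $\C[[z]]$ is faithfully flat over it, they have a solution in $R$.
\end{proof}

\section{Flat connections}\label{sec:flat}

Let $N\ge2$, and let $Y$ be a closed connected oriented $3$-manifold. We write $\tau_k(Y;\Gamma)$ for the $SU(N)$ Witten--Reshetikhin--Turaev invariant at level $k$. Here $k\to\infty$ through multiples of $N$, and $q=e^{i\hbar}$ with $\hbar=2\pi/(k+N)$. Normalizing factors which are polynomially bounded together with their inverses will play no role.

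\begin{thm}\label{thm:flat}
Let $E\subset Y$ be the exterior of a possibly empty link, and let $I\subset\PP(E)$ be an ideal. The following are equivalent.
\begin{enumerate}[(a)]
\item The trace functions of $I$ vanish on $\Hom(\pi_1Y,SU(N))$.
\item For each $n$ there is $m$ such that $\tau_k(Y;e)=O(k^{-n})$ for all $e\in\Fil^m(I)$.
\end{enumerate}
\end{thm}

\subsection{Curve operators}

Choose a Heegaard splitting $Y=H_1\cup H_2$ of genus $g\geq1$. Let $\Sigma=\p H_1\#T^2$, with one marked point in the torus summand, coloured by the invertible object $k\varpi_1$. Let $V_k$ be the Hilbert space that the unitary theory~\cite{Tu,We} assigns to $\Sigma$. A strand passing through the marked line is multiplied by a fixed primitive $N$-th root of unity $\epsilon$.

Let $\MM_\C$ be the variety of $SL_N(\C)$ representations of the punctured surface with holonomy $\epsilon$ around the puncture, up to conjugacy. All these representations are irreducible, and $\MM_\C$ is smooth. The unitary ones form a compact connected real analytic symplectic manifold $\MM\subset\MM_\C$. We need three facts.

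\medskip
(Q1) \emph{Links in the thickened punctured surface act on $V_k$ with norms bounded independently of $k$. Their $R$-span is a $*$-algebra $\AA$. Each free homotopy class is represented by a knot of norm at most $N$.}

Indeed, braids act unitarily, while cups and caps have norm $[N]^{1/2}$. A loop can be drawn with one cup and one cap.

\medskip
(Q2) \emph{Taking trace functions assigns to each combination of links a symbol in $\C[\MM_\C]$, and every regular function occurs. A combination with symbol zero acts by an element of $\hbar\AA$. Commutators lie in $\hbar\AA$, with leading term given by the Poisson bracket.}

By Procesi's theorems~\cite{Pr}, $\C[\MM_\C]$ is generated by traces. The relations are generated by the antisymmetrizer relation, the triviality of $\Lambda^N$, and the relation at the puncture. Each of these, as well as homotopy invariance, holds for the operators modulo $\hbar\AA$. The last assertion is the theorem of Goldman and Turaev~\cite{Go,Tu2}.

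\medskip
The space of the marked torus is one-dimensional, because the centre has exactly one fixed weight when $N$ divides $k$. So the compression body $H_i\natural(T^2\times[0,1])$ defines a unit vector $\psi_i\in V_k$. For a link $\Gamma$ in the summand $\p H_1$, the pairing $\la\psi_1,\Gamma\psi_2\ra$ is $\tau_k(Y;\Gamma)$ up to normalization.

A pair of matrices in $SU(N)$ with commutator $\epsilon$ is unique up to conjugacy and has central stabilizer. So the representations that extend over the compression body form a Lagrangian submanifold $\LL_i\cong SU(N)^g$ of $\MM$, and
$$\LL_1\cap\LL_2=\Hom(\pi_1Y,SU(N)).$$

(Q3) \emph{The symbols of the elements of $\AA$ that kill $\psi_i$ cut out $\LL_i$ transversely. One such element $\Delta_i\ge0$ has kernel $\C\psi_i$, and its other eigenvalues are at least a constant times $\hbar^2$.}

For the first assertion, slide a loop $\gamma$ over a meridian disc with boundary $\delta$. This gives an annihilator with symbol $\tr\gamma\delta-\tr\gamma$, and the matrices $\gamma$ span the matrix algebra. For the second, let $\Delta_i$ be the sum of the operators $[N]-\operatorname{Re}\delta$ over $g$ disjoint meridians $\delta$. On the colour $\lambda$ the operator $\delta$ has eigenvalue $\tr\exp(i\hbar(\lambda+\varrho))$, where $\varrho$ is the Weyl vector, and the estimate follows.

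\subsection{Symbol calculus}

Let $X_1,\dots,X_d$ be the real and imaginary parts of finitely many of the knot operators in (Q1). We choose them so that their symbols embed $\MM_\C$ in $\C^d$, and so that the real points of $\MM_\C$ in the cube $[-N,N]^d$ are exactly $\MM$. This is possible by compactness, since $\MM$ is open in the real locus and an irreducible representation with bounded character is unitary. For $b\in C^\infty(\R^d)$, cut off outside the cube, put
$$\Op(b)=(2\pi)^{-d}\int\hat b(t)\,e^{it_1X_1}\cdots e^{it_dX_d}\,dt .$$
This operator is bounded by a $C^{d+1}$-norm of $b$, and depends only on $b$ near the cube. For polynomial $b$ it is the ordered polynomial in the $X_j$. Let $\TT$ be the space of operator sequences with an asymptotic expansion $\sum\hbar^j\Op(b_j)$.

\begin{lemma}\label{lem:calculus}
The space $\TT$ is a $*$-algebra containing $\AA$. The coefficient of $\hbar^j$ in $\Op(b)\Op(b')$ is given by a bidifferential operator of total order at most $2j$. Moreover $\TT/\hbar\TT=C^\infty(\MM)$, and commutators induce the Poisson bracket. If $H\in\TT$ has real symbol, then conjugation by $e^{itH/\hbar}$ preserves $\TT$ and acts on symbols by the Hamiltonian flow.
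\end{lemma}

\begin{proof}
By (Q2), each element of $\AA$ is an ordered polynomial modulo $\hbar\AA$, so $\AA\subset\TT$. Duhamel's formula lets us reorder a product of exponentials $e^{it_jX_j}$ and elements of $\AA$ to any order in $\hbar$. Each commutator costs a factor $\hbar$ and at most two factors $t_j$, and the remainders grow polynomially in $t$. This gives the expansion of products and adjoints.

Near the cube, a function vanishing on $\MM$ is a smooth combination of the equations of $\MM_\C$. The coefficients can be chosen to depend linearly, continuously and locally on the function. By (Q2) its quantization lies in $\hbar\TT$. So $\TT/\hbar\TT$ is a quotient of $C^\infty(\MM)$.

For the last assertion, solve Heisenberg's equation order by order. The error is controlled because $e^{itH/\hbar}$ is uniformly bounded. It follows that the functions whose quantization is $O(\hbar)$ form a proper ideal which is invariant under all Hamiltonian flows. Since $\MM$ is compact and connected, this ideal is zero.
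\end{proof}

The usual microlocal notions are now available. A sequence is \emph{moderate} if it is $O(\hbar^{-n})$ for some $n$, and \emph{negligible} if it is $O(\hbar^\infty)$. A moderate sequence of vectors $v$ has a wave front set $\WF(v)\subset\MM$. This is the set of points at which no element of $\TT$ with nonzero symbol makes $v$ negligible. It is empty only if $v$ is negligible. In the next subsection all equations are understood modulo negligible terms.

\subsection{An oscillatory integral}

Near a point $y\in\LL_1\cap\LL_2$, choose real analytic Darboux coordinates in which $\LL_1=\{\xi=0\}$ and $\LL_2=\{\xi=dS(x)\}$.

\begin{lemma}\label{lem:model}
There is a moderate sequence $c_k$, not negligible, such that for $b$ supported near $y$
$$\la\psi_1,\Op(b)\psi_2\ra\sim c_k\sum_j\hbar^j\int e^{iS(x)/\hbar}\,D_jb(x)\,dx .$$
The operators $D_j$ are continuous and local, and $D_0b$ is the restriction of $b$ to $\LL_2$ times a nowhere vanishing function.
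\end{lemma}

\begin{proof}
{\bf Step 1: Wave front sets.}
Let $\II_i\subset\TT$ be the left ideal of elements that kill $\psi_i$. By (Q3), its symbols include all functions vanishing on $\LL_i$. So $\WF(\psi_i)\subset\LL_i$. By Lemma~\ref{lem:calculus} this set is invariant under the flows of those functions, and it is nonempty. Hence $\WF(\psi_i)=\LL_i$. The same holds along every subsequence.

{\bf Step 2: Normal form.}
Lift the coordinates to self-adjoint elements $\hat x_j,\hat\xi_j\in\TT$. We can correct them order by order so that the canonical commutation relations hold in the chart. Indeed, the error at each order is a closed $2$-form by the Jacobi identity, and hence exact.

Let $b(x)$ be a moderate family of functions with compact support and with frequencies at most $\delta/\hbar$. Define $b(\hat x)$ by the ordered calculus, and apply it to vectors with wave front set near $y$. For small $\delta$, the unitary groups involved keep the wave front set inside the chart, so the commutation relations can be integrated. Thus on these vectors $b\mapsto b(\hat x)$ is multiplicative, respects adjoints, and satisfies $[\hat\xi_j,b(\hat x)]=-i\hbar(\p_jb)(\hat x)$.

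Write $S_1=0$ and $S_2=S$. By Taylor division at each order, $\II_i$ contains near $y$ elements of the form
$$\hat\xi_j-\p_jS_i(\hat x)-\hbar\,r_j(\hat x),$$
and every element of $\TT$ is congruent to a function of $\hat x$ modulo the left ideal they generate. By Step~1, a function of $\hat x$ that lies in $\II_i$ is negligible. So these elements generate $\II_i$ near $y$. Taking their commutators shows that $\sum r_j\,dx_j$ is closed. Hence near $y$
$$\psi_i=(u_ie^{iS_i/\hbar})(\hat x)\,w_i,\qquad\hat\xi_jw_i=0,$$
where $u_i$ is a formal series in $\hbar$ with nowhere vanishing leading term.

{\bf Step 3: The pairing.}
The functional $\nu(b)=\la w_1,b(\hat x)w_2\ra$ kills all derivatives $\p_jb$. So $\nu(b)=c_k\int b\,dx$ with $c_k$ moderate. By division, $\Op(b)\psi_2$ is a function of $\hat x$ applied to $\psi_2$. This gives the asserted formula.

{\bf Step 4: The constant.}
We show that $w_2$ is a multiple of $w_1$ near $y$. Consider on $\LL_1$ the sheaf of microlocal solutions $v$ of $\II_1v=0$. The normal form of Step~2 holds near every point of $\LL_1$. In it, solutions correspond to vectors killed by the $\hat\xi_j$, and a germ of such a vector extends uniquely over the chart by means of the translations $e^{it\hat\xi_j/\hbar}$. So the sheaf is locally constant.

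Since $\LL_1\cong SU(N)^g$ is simply connected, the local solution $u_1(\hat x)w_2$ extends over $\LL_1$. A partition of unity turns it into a moderate vector $v$ with $\Delta_1v=0$. By the spectral gap in (Q3), $v$ is a multiple of $\psi_1$.

So $w_2=c'_kw_1$ near $y$. By Step~1, neither $c'_k$ nor the local norm of $w_1$ is negligible along any subsequence. Hence $c_k$ is not negligible.
\end{proof}

An oscillatory integral with real analytic phase has an asymptotic expansion in terms $e^{it/\hbar}\hbar^\alpha(\log\hbar)^j$, where $t$ is a critical value. The coefficients are distributions supported on the critical set~\cite{AGV}. Together with a partition of unity, Lemma~\ref{lem:model} therefore gives the following.

\begin{corollary}\label{cor:finite}
For each $n$ there is a finite-dimensional space of distributions on $\R^d$, supported in $\LL_1\cap\LL_2$, containing a sequence $\nu_k$ such that
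$$\la\psi_1,\Op(b)\psi_2\ra=\nu_k(b)+O(\hbar^n)\qquad\text{for all }b\in C^\infty(\R^d).$$
\end{corollary}

\subsection{Proof of Theorem~\ref{thm:flat}}

\emph{(a) implies (b).} Isotope an element~\eqref{eq:fil} into a collar of the Heegaard surface. Move $f_1$ to the top by crossing changes. A correction of order $j$ involves $f_1$ and at most $j$ other factors, so it again lies in $\Fil^m(I)$. By induction on the number of factors, it suffices to treat operator products $z^jf_1\cdots f_rg$.

By Lemma~\ref{lem:calculus}, the coefficient of $\hbar^i$ in such a product is the quantization of a function that vanishes to order at least $m-2i$ on $\LL_1\cap\LL_2$. The distributions in Corollary~\ref{cor:finite} have bounded order. So for large $m$ they kill all coefficients with $i<n$, and (b) follows.

\medskip
\emph{(b) implies (a).} Let $f$ be a combination of disjoint links with class in $I$. Choose the Heegaard surface so that it contains these links. Then the operator $f^m$ is a union of parallel copies of $f$ in $E$. Given $n$, we claim that for large $m$
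\begin{equation}\label{eq:flat}
\la\psi_1,f^m\,b\,\psi_2\ra=O(\hbar^n)\qquad\text{for all }b\in\AA .
\end{equation}
For a link $b$ in the summand $\p H_1$, this is (b). In general, the pairing is the invariant of a link in $Y\#T^3$, and only $b$ crosses the connected sum sphere. It has equally many strands in both directions. Only the invariant part of their tensor product contributes. The projection onto that part is a combination of cap--cup tangles with coefficients in $R$. This cuts $b$ into a link in $Y$ and a link in the other summand, whose invariant is bounded by (Q1). The claim follows.

The functional $b\mapsto\la\psi_1,f^m\Op(b)\psi_2\ra$ is also approximated to order $\hbar^n$ by a sequence in a finite-dimensional space of compactly supported distributions. Finitely many polynomials separate the elements of that space. So~\eqref{eq:flat} holds with $\Op(b)$ in place of $b$, for every smooth function $b$.

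Suppose that the symbol of $f$ is nonzero at $y\in\LL_1\cap\LL_2$. If $b$ is supported near $y$, then $\Op(b)$ is divisible by $f^m$ to any order in $\hbar$. So $\la\psi_1,\Op(b)\psi_2\ra$ is negligible. Allowing $b$ to be a series in $\hbar$, we can realize any amplitude $b_0\in C_c^\infty$ near $y$ in Lemma~\ref{lem:model}. Thus $\int e^{iS/\hbar}b_0\,dx$ is negligible along a subsequence. Near $y$ there is only one critical value, so all coefficients of its asymptotic expansion vanish. This contradicts Lemma~\ref{lem:osc}. \qed

\section{Proof of the Rigidity Theorem~\ref{thm:rigid}}\label{sec:proof}

The second assertion is Proposition~\ref{prop:product}. For the first, we use Lackenby's theorem~\cite{La}: for all large $n$, a knot whose $1/n$-surgery is orientation-preservingly diffeomorphic to that of $K$ is isotopic to $K$. Fix such an $n\geq2$, and let $Y,Y'$ be the $1/n$-surgeries on $K,K'$. Since $E'$ is aspherical, (E) gives a map $Y\to Y'$ of degree one, inducing an epimorphism $h:\pi_1Y\to\pi_1Y'$. We show that $h$ is injective.

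Fix $N\ge2$. Let $U$ and $U'$ be the sets of $SU(N)$ representations of $\pi_1Y$ and $\pi_1Y'$, and let $\C[U]$ and $\C[U']$ be their algebras of trace functions. These algebras are reduced and finitely generated. Let $I'\subset\PP(E')$ be the ideal of elements vanishing on $U'$, and put $I=\Phi_0^{-1}(I')$.

{\bf Step 1: $I$ vanishes on $U$.}
For a link $\Gamma$ in $E$ or $E'$, let $\wri(\Gamma)$ be the sum of the entries of its linking matrix in $S^3$. Let $t$ be the linear operator $t(\Gamma)=q^{\wri(\Gamma)/2N}\Gamma$. Both $t$ and $t^{-1}$ preserve each $\Fil^m$, since the term of order $j$ in their expansion depends on at most $2j$ factors.

The surgery formula and the relation between $\mathfrak{sl}_N$ and $\mathfrak{gl}_N$ invariants give
$$\tau_k(Y;t\Gamma)=\sum_\lambda w_{k,\lambda}\,q^{-|\lambda|\lk(K,\Gamma)/N}Z_K(\Gamma)(\lambda).$$
The weights $w_{k,\lambda}$ depend only on the slope, so the same formula holds for $K'$. Adding $(1,\dots,1)$ to $\lambda$ multiplies $Z_K(\Gamma)$ by $q^{\lk(K,\Gamma)}$. So an identity $Z_K(e)=Z_{K'}(e')$ holds separately for each value of the linking number. It therefore implies $\tau_k(Y;te)=\tau_k(Y';te')$ for large $k$.

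By Theorem~\ref{thm:flat}, $I'$ satisfies condition (b) for $Y'$. By Corollary~\ref{cor:rational} and the last identity, $I$ satisfies (b) for $Y$. By Theorem~\ref{thm:flat} again, $I$ vanishes on $U$.

{\bf Step 2: Counting components.}
Step~1 says that $\C[U]$ is a quotient of the subalgebra $\PP(E)/I\subset\C[U']$. On the other hand, $h$ makes $\C[U']$ a quotient of $\C[U]$.

To a reduced finitely generated algebra associate the numbers of its irreducible components in each dimension. Order these sequences lexicographically, starting with the highest dimension. Passing to a finitely generated subalgebra does not increase the sequence. Passing to a proper reduced quotient decreases it. Choosing a finitely generated subalgebra of $\PP(E)/I$ that maps onto $\C[U]$, we conclude that $\C[U]\to\C[U']$ is an isomorphism.

{\bf Step 3: Conclusion.}
Let $\gamma\in\ker h$. The function $\tr\gamma-N$ vanishes on $U'$, hence on $U$. So $\gamma$ acts trivially in every $SU(N)$ representation, for every $N$. Since $\pi_1Y$ is residually finite~\cite{He}, $\gamma=1$.

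Thus $Y\to Y'$ has degree one and is an isomorphism on fundamental groups, so it is an orientation-preserving homotopy equivalence. Both manifolds are homology spheres, and they are irreducible by~\cite{GL}. By geometrization and Mostow--Waldhausen rigidity they are orientation-preservingly diffeomorphic. By the choice of $n$, the knot $K'$ is isotopic to $K$. \qed

\appendix
\section{Oscillatory integrals}\label{sec:app}

\begin{lemma}\label{lem:osc}
Let $S$ be real analytic near $0\in\R^n$ with $dS(0)=0$. In every neighbourhood of $0$ there is $b\in C_c^\infty$ such that $I(\tau,b)=\int e^{i\tau S}b\,dx$ is not rapidly decreasing as $\tau\to+\infty$.
\end{lemma}

\begin{proof}
We may assume $S(0)=0$ and $S\not\equiv0$. Suppose that all these integrals are rapidly decreasing. Below, $C$ denotes constants independent of $m$ and $\tau$.

Choose cutoff functions $\chi_m$, supported in a fixed small ball and equal to $1$ on a fixed smaller one, with $|\p^\beta\chi_m|\le(Cm)^{|\beta|}$ for $|\beta|$ up to a large multiple of $m$; see~\cite[\S1.4]{Ho}. The functions $b_m=\chi_me^{-m|x|^2}$ satisfy the same estimates. Resolve the singularities of $S$, and use a partition of unity of the same kind. Then $I(\tau,b_m)$ is a fixed finite sum of integrals
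$$\int_{y\ge0}e^{\pm i\tau y^\alpha}g(y)\,dy,\qquad\alpha\ne0,\quad|\p^\beta g|\le C(Cm)^{|\beta|}.$$

Put $\vartheta=\tau\p_\tau$. If $\alpha_i\neq0$, integration by parts shows that $\alpha_i\vartheta+j$ acts on such an integral as $j-1-y_i\p_i$ acts on $g$. The product of these operators over $1\le j\le\alpha_im$ is $\pm y_i^{\alpha_im}\p_i^{\alpha_im}$. Let $Q(\vartheta)$ be the product of all these factors, over all $i$ and all charts. Its degree is $O(m)$.

The function $Q(\vartheta)I(\tau,b_m)$ is a sum of integrals with amplitudes $y^{m\alpha}g'$, where $|\p^\beta g'|\le(Cm)^{\deg Q+|\beta|}$. A further integration by parts trades a factor $y^\alpha$ for a factor of size $Cm/\tau$. We do this $m$ times. Then we use van der Corput's estimate, which bounds each integral by $C\tau^{-\delta}$ times the $C^1$-norm of its amplitude, for some $\delta\in(0,1)$. For $\tau\geq1$ we obtain
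$$|Q(\vartheta)I(\tau,b_m)|\le(Cm)^{\deg Q+m}\,\tau^{-m-\delta}.$$

By assumption $I(\tau,b_m)$ and its $\vartheta$-derivatives are rapidly decreasing. So we can invert each factor $\alpha_i\vartheta+j$ by integrating from infinity. This divides the bound by $\alpha_i(m+\delta)-j$. The product of these numbers is at least $(m/C)^{\deg Q}$. Hence
$$|I(\tau,b_m)|\le(Cm/\tau)^m .$$
For $\tau=m/\eps$ with $\eps$ small, this is exponentially small in $m$.

But then $I(\tau,b_m)=\int\chi_m\,e^{i\tau(S+i\eps|x|^2)}dx$. The phase has a nondegenerate critical point at $0$, and positive imaginary part elsewhere. By stationary phase~\cite[Theorem~7.7.5]{Ho} the integral is asymptotic to a nonzero multiple of $\tau^{-n/2}$. This is a contradiction.
\end{proof}

\end{document}
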